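\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\s{\mathbb S}
\def\N{\mathcal N}
\def\HH{\mathcal H}
\def\D{\partial}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\Si{\Sigma}
\def\la{\lambda}
\def\eps{\varepsilon}
\def\wt{\widetilde}
\def\htop{h_{\rm top}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Braids and polygons in the 3-sphere]{The Braid Action on Polygons in the 3-sphere up to Symplectic Isotopy}
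\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the kernel of the map from the pure braid group to the symplectic mapping class group of every smooth moduli space $M_r$ of $n$-gons with fixed side-lengths in the 3-sphere. A braid is symplectically isotopic to the identity exactly when its mapping class becomes trivial after forgetting the sides whose length is not $\pi/2$. Moreover, the stretch factor of the remaining braid bounds from below the topological entropy of every symplectomorphism in the isotopy class. The entropy bound extends to the relative $SU(2)$ character varieties of all surfaces with at least two traceless boundary circles. No monotonicity is assumed. We realize $M_r$ inside a reduction of the moduli space of a closed surface, and use high powers of Dehn twists to localize instanton Floer homology at the prescribed side-lengths.
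\end{abstract}

\maketitle

\section{Introduction}

In this paper we decide which pure braids act on the moduli space of polygons in $\s^3$ by Hamiltonian diffeomorphisms. The symplectic geometry of this space was worked out by Treloar \cite{Tr}, following the treatment of Euclidean polygons by Kapovich and Millson \cite{KaM}.

Identify $\s^3$ with $SU(2)$ and let $r\in(0,\pi)^n$. The moduli space of closed $n$-gons with side-lengths $r$ is
$$
M_r=\{(g_1,\dots,g_n)\in SU(2)^n:\ \tr g_j=2\cos r_j,\ g_1\cdots g_n=1\}/SU(2).
$$
We assume that $M_r$ is nonempty and that none of its polygons lies in a great circle. Then $M_r$ is a closed symplectic manifold of dimension $2n-6$. The pure braid group acts on it through the pure mapping class group $\Ga_n$ of the $n$-punctured sphere, so there is a homomorphism
$$
\Ga_n\longrightarrow\pi_0\Symp(M_r).
$$
In \cite[\S5]{Tr} each generator is written as the time one flow of half the square of a length function. These functions need not be smooth, and the question is whether their singularities can be avoided.

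Let $m$ be the number of sides of length $\pi/2$. We write $\phi\mapsto\bar\phi$ for the map $\Ga_n\to\Ga_m$ which forgets the other $n-m$ punctures. The group $\Ga_m$ is trivial for $m\le3$.

Our main result is the following.

\begin{thm}\label{main}
An element $\phi\in\Ga_n$ acts on $M_r$ by a map symplectically isotopic to the identity if and only if $\bar\phi=1$. Thus the image of the pure braid group in $\pi_0\Symp(M_r)$ is isomorphic to $\Ga_m$.
\end{thm}

We also measure how complicated the remaining classes are. For a mapping class $\phi$, let $\la(\phi)$ be the largest stretch factor of a pseudo-Anosov piece in its Nielsen--Thurston decomposition, normalized by $\la(\phi^k)=\la(\phi)^k$. Put $\la(\phi)=1$ if there is no such piece.

\begin{thm}\label{entropy}
If a symplectomorphism $f$ of $M_r$ is symplectically isotopic to $\phi\in\Ga_n$, then
$$\htop(f)\ge\log\la(\bar\phi).$$
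\end{thm}

\begin{cor}\label{smooth}
The kernel of $\pi_0\Symp(M_r)\to\pi_0\Diff(M_r)$ contains $\Ga_m$. If $m\ge4$, then for every $L$ it contains a class all of whose representatives have entropy greater than $L$.
\end{cor}

The space $M_r$ is a relative character variety of the $n$-holed sphere, and the same definitions make sense in any genus (see \S2.1).

\begin{thm}\label{genus}
Let $M_r$ be a relative $SU(2)$ character variety of a surface of genus $g\ge1$, containing no reducible representation, and suppose $m\ge2$. Then the inequality of Theorem \ref{entropy} holds for every pure mapping class $\phi$. If $\phi$ is trivial in $\pi_0\Symp(M_r)$, then $\bar\phi=1$. The pure mapping class group injects into $\pi_0\Symp(M_r)$ if and only if $m=n$.
\end{thm}

\medskip

\noindent The plan of the paper is this.

In section 2, we collect background on bending flows, instanton homology and entropy.

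In section 3, we show that the braids with $\bar\phi=1$ are Hamiltonian.

In section 4, we compute the instanton homology of a 3-manifold built from two curves on a surface.

In section 5, we prove the entropy bound.

In section 6, we deduce the statements about isotopy classes.

\medskip

The question of faithfulness goes back to Dostoglou and Salamon \cite{DoS}, who asked it for closed surfaces. The closest earlier results are these.
\begin{itemize}
\item For $m=n=5$ the space $M_r$ is the monotone five-point blow-up of $\C P^2$. Seidel \cite{Se} showed that $\Ga_5$ injects, and Evans \cite{Ev} computed the whole symplectic mapping class group. Li, Li and Wu \cite{LLW} showed that for any symplectic form on this 4-manifold the homologically trivial part of the group is $1$, $\Ga_4$ or $\Ga_5$. Their methods are four-dimensional.
\item For the odd character variety of a closed surface, faithfulness is due to Smith \cite{Sm} in genus two, where he also treats the growth of Floer homology, and to Daemi and Scaduto \cite{DaS1} in general. The use of instanton homology for this problem follows \cite{DoS} and \cite{DaS1}.
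\item The traceless varieties of punctured surfaces are studied with instanton methods by Daemi and Scaduto in \cite{DaS2}. This is the case $m=n$, and we claim no priority for injectivity in that case.
\end{itemize}
The spaces in the last two items are monotone, whereas $M_r$ in general is not. We use no Floer theory on $M_r$ itself. The main new step is Proposition \ref{local}, which extracts information about arbitrary side-lengths from the ordinary instanton homology of a sequence of mapping tori.

\section{Bending flows, instanton homology and entropy}

\subsection{Character varieties and bending}
Let $S$ be a compact connected oriented surface of genus $g$ with boundary circles $\D_1,\dots,\D_n$. From now on $M_r$ is the space of conjugacy classes of representations $\rho:\pi_1S\to SU(2)$ with $\tr\rho(\D_j)=2\cos r_j$, where $r\in(0,\pi)^n$. We assume that it is nonempty and that all these representations are irreducible. We number the circles so that $r_j=\pi/2$ exactly for $j\le m$.

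The tangent space of $M_r$ is the image of $H^1(S,\D S;{\rm ad}\,\rho)$ in $H^1(S;{\rm ad}\,\rho)$, and the symplectic form is the cup product; see \cite[\S6]{Tr} for polygons. Since $M_r$ is a moduli space of parabolic bundles with fixed determinant \cite{MS}, we have $H^1(M_r;\R)=0$ \cite{Ho}. So symplectic isotopies are Hamiltonian.

Let $\Mod(S)$ be the mapping class group of $S$ relative to the boundary. Its quotient by the boundary twists is the pure mapping class group. Let $\bar S$ be $S$ with discs glued to the circles $\D_j$, $j>m$. Then $\bar\phi$ is a pure mapping class of $\bar S$. All curves are simple and closed, $T_c$ is the Dehn twist about $c$, and $i(\cdot,\cdot)$ is the geometric intersection number. We use \cite{FM} for facts about surfaces, in particular the bigon criterion and the formula $i(a,T_c^ka)=|k|\,i(a,c)^2$.

We need a second moduli space. Let $\Si$ be a closed oriented surface of genus at least two, and let $P\to\Si$ be the nontrivial $SO(3)$-bundle, trivialized outside a disc $D$. Put
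$$
\N=\{\rho:\pi_1(\Si-D)\to SU(2):\ \rho(\D D)=-1\}/SU(2).
$$
This is a closed symplectic manifold. By an \emph{automorphism} of $P$ we mean one covering an orientation-preserving diffeomorphism of $\Si$. Automorphisms act symplectically on $\N$. A diffeomorphism which is the identity on $D$ lifts to $P$ by means of the trivialization. A class in $H^1(\Si;\Z/2)$ gives a gauge transformation, which multiplies $\rho$ by the corresponding character with values $\pm1$.

On either moduli space, and for a curve $c$ (disjoint from $D$), write $\rho(c)=\exp(\ell_cu)$, where $\ell_c\in[0,\pi]$ and $u$ is a unit imaginary quaternion. Where $0<\ell_c<\pi$, the \emph{bending flow} $\Psi_c^s$ cuts the flat bundle along $c$ and reglues it by $\exp(su)$. With suitable normalizations the following hold \cite{Go}, \cite{GX}.
\begin{itemize}
\item $\Psi_c^s$ is the Hamiltonian flow of $\ell_c$. It has period $2\pi$, and period $\pi$ if $c$ separates.
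\item $T_c$ reglues by $\rho(c)$, so $T_c(x)=\Psi_c^{\ell_c(x)}(x)$.
\item The flows of disjoint curves commute and preserve each other's length functions.
\end{itemize}
If $\chi$ is smooth and is even about those of the points $0,\pi$ which are values of $\ell_c$, then $\chi(\ell_c)$ is a smooth function of $\tr\rho(c)$. Its time one map is $\Psi_c^{\chi'(\ell_c)}$ where $0<\ell_c<\pi$, and the identity elsewhere.

\subsection{Instanton homology}
Let $Y$ be a closed connected oriented 3-manifold with an $SO(3)$-bundle which is nontrivial on some closed oriented surface. Let $I(Y)$ be its instanton homology over $\C$, in the relatively $\Z/8$-graded version of \cite[\S7]{KrM}. It carries commuting operators of even degree, $\mu({\rm pt})$ and $\mu(R)$, the latter depending linearly on $[R]\in H_2(Y)$. If $R$ is connected of genus $k\ge1$ and the bundle is nontrivial on $R$, then $I(Y|R)$ denotes the simultaneous generalized eigenspace of $(\mu(R),\mu({\rm pt}))$ for $(2k-2,2)$. We use the following known results.

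\begin{itemize}
\item[(I1)] $I(-Y)$ is dual to $I(Y)$. Connected cobordisms with bundles induce multilinear maps. These are defined up to sign, are compatible with gluing, and intertwine the operators of homologous classes. If the bundle is nontrivial on an embedded sphere, there are no flat connections and $I(Y)=0$.

\item[(I2)] On the generalized $2$-eigenspace of $\mu({\rm pt})$, the eigenvalues of the operator of any connected surface of genus $k\ge1$ lie in $[2-2k,2k-2]$ \cite[Proposition 7.5]{KrM}.

\item[(I3)] Let $Y_1,Y_2$ each contain a copy of $R$. Let $Y$ be obtained by cutting along both copies and gluing the two pieces cyclically by bundle isomorphisms. The excision cobordism, which is a product away from the copies of $R$, induces an isomorphism $I(Y_1|R)\otimes I(Y_2|R)\cong I(Y|R)$ \cite[Theorem 7.7]{KrM}. Also $I(S^1\times R|R)=\C$ \cite{Mu}, \cite[Proposition 7.4]{KrM}. Combining a mapping torus with that of the inverse map, we get $I(Y|R)=\C$ whenever $Y$ fibers over the circle with fiber $R$.

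\item[(I4)] Let $K\subset Y$ be a framed knot, with a trivialization of the bundle over $K$. The surgeries $Y_0$ and $Y_1$ carry bundles, and there is an exact triangle
$$I(Y)\to I(Y_0)\to I(Y_1)\to I(Y)$$
whenever the three groups are defined. The maps are induced by 2-handle cobordisms, whose bundles are constructed in a neighborhood of $K$. The two trivializations over $K$ give the two extensions of the bundle over the surgery disc in $Y_0$. This is Floer's theorem; see \cite{BD} and \cite[Theorem 2.1 and \S3]{Sc}. By (I1) the triangle restricts to $I(\cdot|R)$ when $R$ is disjoint from $K$.

\item[(I5)] Let $F$ be an automorphism of $P$ with mapping torus $Y_F$. A symplectomorphism of $\N$ which is Hamiltonian isotopic to $F$ and has nondegenerate fixed points has at least $\frac12\dim I(Y_F)$ of them. Indeed, by \cite{DoS} its fixed point Floer homology is the quotient of $I(Y_F)$ by an involution of degree four.
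\end{itemize}

\subsection{Volume growth}
For a diffeomorphism $G$ of a closed Riemannian manifold $X$ and a closed set $A\subset X$, let $V(G,A)$ be the volume of $\{(x,Gx):x\in A\}\subset X\times X$. The next lemma is a Crofton inequality of the kind used in \cite{CGG}.

\begin{lem}\label{crofton}
Let $X$ be symplectic and let $\delta>0$. There is a constant $C$ with the following property. For every diffeomorphism $G$ there is a Hamiltonian diffeomorphism $\psi$ such that the fixed points of $\psi G$ are nondegenerate and number at most $C\,V(G,\{x:d(x,Gx)\le\delta\})$.
\end{lem}

\begin{proof}
Choose functions $H_1,\dots,H_q$ whose differentials span every cotangent space, and let $\psi_s$ be the time one map of $\sum s_iH_i$. For $s$ near a small closed ball $\mathbb B\subset\R^q$, the map $\psi_s$ moves points by at most $\delta$, and $E(s,y)=(\psi_s(y),y)$ is a submersion to $X\times X$. Let $W\subset\mathbb B\times X$ be the preimage of the graph of $G$. It has dimension $q$. The fibers of $E$ have bounded volume, and $dE$ is bounded below on their normal spaces. The coarea formula therefore gives
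$$\vol W\le C'\,V(G,\{x:d(x,Gx)\le\delta\}),$$
with $C'$ independent of $G$. The fiber of $W\to\mathbb B$ over $s$ corresponds to the fixed set of $\psi_sG$, and $s$ is a regular value exactly when these fixed points are nondegenerate. The integral over $\mathbb B$ of their number is at most $\vol W$. By Sard's theorem some regular value gives at most the average.
\end{proof}

We use three theorems on entropy. In the first two, $G$ is a $C^\infty$ diffeomorphism of $X$.
\begin{itemize}
\item[(E1)] If $L$ is a compact submanifold and $A$ is a compact invariant set, then $\limsup\frac1k\log\vol G^k(L\cap A)\le\htop(G|A)$. This follows by covering $A$ with Bowen balls and applying Yomdin's local estimate \cite{Yo}, \cite{Gr}: for each $t>0$ there are $\delta,C$ such that $\vol G^k(L\cap U)\le Ce^{tk}$ for every $(k,\delta)$-Bowen ball $U$.
\item[(E2)] If compact invariant sets $A_\eps$ decrease to $A$, then $\htop(G|A_\eps)\to\htop(G|A)$. This follows from the variational principle and the upper semicontinuity of measure-theoretic entropy \cite{Ne}.
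\item[(E3)] The entropy of a continuous map of a compact metric space is at most the entropy of a factor plus the supremum of the entropies of the fibers \cite[Theorem 17]{Bo}.
\end{itemize}

\section{Hamiltonian braids}

\begin{defn}
A curve in $S$ is \emph{soft} if it is parallel to a boundary circle, or if it bounds a pair of pants with two circles $\D_i,\D_j$ where $j>m$. Let $\Delta\subset\Mod(S)$ be the subgroup generated by the twists about soft curves. It is a normal subgroup.
\end{defn}

The following observation refines \cite[\S5]{Tr}; compare \cite{Se} and \cite{WW}.

\begin{prop}\label{soft}
The group $\Delta$ acts on $M_r$ by Hamiltonian diffeomorphisms.
\end{prop}

\begin{proof}
Boundary twists act trivially. Let $c$ bound a pair of pants with $\D_i$ and $\D_j$, where $j>m$. If $\ell_c$ takes the value $0$ then $r_i=r_j$, and if it takes the value $\pi$ then $r_i+r_j=\pi$. Since $r_j\ne\pi/2$, it omits one of these values. If it omits $\pi$, then $\frac12\ell_c^2$ is smooth and has time one map $T_c$. If it omits $0$, then $\frac12(\pi-\ell_c)^2$ is smooth. Its time one map $\Psi_c^{\ell_c-\pi}$ is again $T_c$, because $c$ separates.
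\end{proof}

\begin{cor}\label{easy}
If $g=0$ and $\bar\phi=1$, then $\phi$ is Hamiltonian on $M_r$.
\end{cor}

\begin{proof}
By the Birman exact sequence, the kernel of $\Ga_j\to\Ga_{j-1}$ is generated by twists about curves surrounding the $j$-th puncture and one other. For $j>m$ these lift to twists about soft curves in $S$. So $\Delta$ maps onto the kernel of $\Ga_n\to\Ga_m$.
\end{proof}

Now suppose $m\ge2$ and put $l=n-m$. Cut $S$ into a chain of pairs of pants $P_1,\dots,P_l$ followed by a surface $S_0$ of genus $g$. Here $P_j$ contains $\D_{m+j}$, the first piece $P_1$ also contains $\D_m$, and $S_0$ contains $\D_1,\dots,\D_{m-1}$. If $l=0$ then $S_0=S$. The complement of $S_0$ in $\bar S$ is a collar of $\D_m$. So for each curve $c\subset S$ there is a curve $c^0\subset S_0$, unique up to isotopy, which is isotopic to $c$ in $\bar S$.

\begin{lem}\label{push}
If $c$ bounds a pair of pants with $\D_1$ and $\D_2$, then $T_c\in\Delta\,T_{c^0}$.
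\end{lem}

\begin{proof}
Such a curve is determined by an arc $v$ from $\D_1$ to $\D_2$. Two arcs which are isotopic in $\bar S$ differ by isotopies in $S$ and by moves across a circle $\D_j$, $j>m$. Such a move takes place in a pair of pants, namely a neighborhood of $\D_1$, an initial part of $v$, and $\D_j$. The two arcs in question cross this pair of pants from $\D_1$ to its third boundary circle, which is soft. So they differ by a power of the twist about that circle. Hence the coset $\Delta\,T_c$ depends only on the isotopy class of $c$ in $\bar S$.

If $m\ge3$, then $c^0$ also bounds a pair of pants with $\D_1$ and $\D_2$, and we are done. If $m=2$, then $c^0$ bounds a disc with holes $\D_1,\dots,\D_n$. Up to boundary twists, the full twist $T_{c^0}$ is the product of the standard pure braid generators $T_{c_{ij}}$, one for each pair $i<j$. All of these except $T_{c_{12}}$ lie in $\Delta$, and $c_{12}$ is isotopic to $c$ in $\bar S$.
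\end{proof}

\section{Floer homology and intersection numbers}

\subsection{Marked curves}
In this section $\Si$ is any closed oriented surface of genus at least two, with its bundle $P$. Let $R$ be a surface of genus one less, also with the nontrivial bundle.

A \emph{marked curve} $a$ is an isotopy class of nonseparating curves in $\Si$ together with a homotopy class of trivializations of $P$ over it. Each nonseparating curve has two markings, and $a^-$ denotes $a$ with the other marking. Let $C_a$ be $\Si\times[0,1]$ with a 2-handle attached along $a\times1$. The marking extends $P$ over $C_a$. We choose an identification of the new boundary component, with its bundle, with $R$. Gluing along both $\Si$ and $R$, we define
$$
Y(a,b)=(-C_a)\cup C_b,\qquad H(a,b)=I(Y(a,b)|R),\qquad h(a,b)=\dim H(a,b).
$$
By (I3), $h(a,b)$ does not depend on the identifications with $R$. By (I1) it is symmetric.

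\begin{thm}\label{hi}
If $a\ne b$ as marked curves, then $h(a,b)=i(a,b)$.
\end{thm}

Formulas of this type in other Floer theories are found in \cite{KS}, \cite{LOT} and \cite{Sm}. For sutured manifolds the upper bound is a case of \cite{BLY}. What we need is the lower bound.

\begin{lem}\label{base}
Theorem \ref{hi} holds when $i(a,b)\le1$.
\end{lem}

\begin{proof}
If $i(a,b)=1$ the two handles cancel, so $Y(a,b)$ fibers with fiber $R$ and (I3) applies. If $b=a^-$, the two core discs form a sphere on which the bundle is nontrivial. Suppose $a$ and $b$ are disjoint and not isotopic, and let $k$ be the genus of $R$. Compressing $\Si$ along both curves gives a surface homologous to $R$. It is either connected of genus $k-1$, or has two components whose genera are positive and add up to $k$. If it is a sphere, (I1) applies. Otherwise (I2) bounds the relevant eigenvalues of $\mu(R)$ by $2k-4$.
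\end{proof}

\subsection{Products}
Given marked curves $a_1,\dots,a_k$, take the product of $\Si\sqcup R$ with a $2k$-gon and attach the manifolds $C_{a_j}\times[0,1]$ over alternate sides. The resulting 4-manifold $W(a_1,\dots,a_k)$ has the boundary components $Y(a_j,a_{j+1})$, and their copies of $R$ are homologous. It defines a multilinear form
$$\langle x_1,\dots,x_k\rangle,\qquad x_j\in H(a_j,a_{j+1}),$$
with indices taken cyclically. All elements below are homogeneous for the $\Z/2$-grading, and then these forms are cyclically symmetric up to sign.

For $k=2$ we get the perfect pairing of (I1). For $k=3$ we get a product $H(a,b)\otimes H(b,c)\to H(a,c)$, defined by $\langle xy,z\rangle=\langle x,y,z\rangle$. For $k=4$ we may cut $W$ along $Y(a_1,a_3)$ or along $Y(a_2,a_4)$, and so
\begin{equation}\label{four}
\langle x_1x_2,x_3x_4\rangle=\pm\langle x_2x_3,x_4x_1\rangle.
\end{equation}
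We write $[a,b,c]$ for the statement that the product $H(a,b)\otimes H(b,c)\to H(a,c)$ is nonzero. This statement is invariant under cyclic permutations.

Two curves $a,b$ which meet once have two resolutions, $T_b^{\pm1}a=T_a^{\mp1}b$. The next lemma singles out one of the two signs, the same for all pairs. We call the corresponding resolution $a*b$, so that the other is $b*a$. A computation in the one-holed torus shows that $(a*b)*a=b$ as unmarked curves.

\begin{lem}\label{triangle}
Let $a,b$ be marked curves with $i(a,b)=1$. There is a marking of $a*b$ such that for every marked curve $c$,
$$h(c,a*b)\le h(c,a)+h(c,b),$$
with strict inequality if and only if $[a,b,c]$. Changing the marking of $a$ changes that of $a*b$.
\end{lem}

\begin{proof}
Let $K$ be a copy of $b$ in the collar of $\Si$ in $C_a$, with the surface framing. The $1$-surgery reglues $C_a$ by a lift of $T_b^{\pm1}$, so it gives $C_{a*b}$ and defines the marking. The $0$-surgery gives $C_b\cup_R(-C_b)\cup_\Si C_a$. Since $a$ meets $b$ once, the last two pieces form a product, and the result is $C_b$. We choose the trivialization over $K$ to obtain the given marking of $b$. After correcting the identifications with $R$ by excision, (I4) gives an exact triangle
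$$H(c,a)\to H(c,b)\to H(c,a*b)\to H(c,a).$$

The first map is induced by a cobordism $(-C_c\times[0,1])\cup X$, where $X$ and its bundle do not depend on $c$. The boundary of $X$ consists of $Y(a,b)$ and the mapping torus used for the excision, at which a fixed generator is inserted. This cobordism is also $W(c,a,b)$ with $X$ attached along $Y(a,b)$. So the first map is $u\mapsto\pm ux$, where $x$ is the component in $H(a,b)\cong\C$ of the relative invariant of $X$.

For $c=(a*b)^-$ we have $h(c,a)=1$ and $h(c,a*b)=0$, so $x\ne0$. For general $c$, the inequality is strict exactly when the first map is nonzero. Since $x$ spans $H(a,b)$, this is the statement $[c,a,b]$.
\end{proof}

\begin{lem}\label{cross}
Let $i(a,b)=1$. If $[b,a,c]$ and $[a,b,d]$, then $[d,a,c]$. In particular $h(c,d)\neq0$.
\end{lem}

\begin{proof}
Choose $x_1\in H(a,c)$, $x_2\in H(c,b)$, $x_3\in H(b,d)$ and $x_4\in H(d,a)$ with $x_1x_2\ne0$ and $x_3x_4\ne0$. These products lie in dual one-dimensional spaces, so the left side of \eqref{four} is nonzero. Hence $x_4x_1\ne0$.
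\end{proof}

Taking $d=c^-$ shows that $\max\{h(c,a*b),h(c,b*a)\}=h(c,a)+h(c,b)$. This is a familiar identity for intersection numbers; compare \cite{Lu}.

\subsection{Proof of Theorem \ref{hi}}
Let $\al,\be$ be marked curves in minimal position, and orient them. We use induction on $\nu=i(\al,\be)$, and may assume $\nu\ge2$.

A \emph{shortcut} is an embedded arc $e$ which meets $\al$ only at its two endpoints and joins the left side of $\al$ to the right side. Its endpoints cut $\al$ into arcs $\al_1,\al_2$. The curves $a_j=\al_j\cup e$ can be perturbed to meet once, and $\al$ is one of their resolutions. We number and mark them so that $\al=a_1*a_2$, and put $\al'=a_2*a_1$. Then $i(\al,\al')=2$.

Let $c$ be disjoint from $e$ and in minimal position with $\al$. Since $i(c,\al)\le i(c,a_1)+i(c,a_2)$, we must have
\begin{equation}\label{count}
i(c,a_j)=|c\cap\al_j|,\qquad j=1,2.
\end{equation}
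We draw two consequences from the inductive hypothesis.

\smallskip
\noindent(A) \emph{Suppose $\be$ misses $e$ and meets both $\al_1$ and $\al_2$. Then $h(\al,\be)=\nu$ unless $[a_1,a_2,\be]$. In particular $h(\al,\be)=\nu$ if there is a marked curve $c$ with $[a_2,a_1,c]$ and $h(c,\be)=0$.}

This follows from \eqref{count} and Lemmas \ref{triangle} and \ref{cross}.

\smallskip
\noindent(B) \emph{Let $c$ be a marked curve in minimal position with $\al$, with $3\le i(c,\al)\le\nu$. Suppose one of the arcs into which $\al$ cuts $c$ is isotopic to $e$ through shortcuts. Then $[a_2,a_1,c]$.}

To see this, place $e$ alongside that arc. By \eqref{count} the numbers $i(c,a_j)$ are positive with sum $i(c,\al)$. The arc forms a bigon with $\al'$, so $i(c,\al')\le i(c,\al)-2$. Also $c$ is not isotopic to $\al'$, because $i(c,\al)\ne2$. By induction $h(c,\al')<h(c,a_1)+h(c,a_2)$, and Lemma \ref{triangle} applies.

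\smallskip
Call the pair $\al,\be$ \emph{alternating} if the signs of the intersection points alternate along both curves. A \emph{region} is a component of $\Si-(\al\cup\be)$, and a \emph{cycle} is a boundary component of a region. For an alternating pair, every edge of $\be$ leaves $\al$ and returns to it on the same side, and vice versa. So each cycle stays on one side of $\al$ and on one side of $\be$, and the four corners at a vertex lie on four different cycles. Some region has cycles on both sides of $\al$. For otherwise each region could be labeled left or right, with equal labels across the edges of $\be$, and $\al$ would separate. The same holds for $\be$.

\medskip
\noindent\emph{Case 1: $\nu=2$ and the signs are equal.}
Take $e$ parallel to an edge of $\be$. Then $i(\be,a_j)=1$ and $i(\be,\al')=0$. If $\be$ is not isotopic to $\al'$, put $c=\be^-$. Otherwise let $c$ be the band sum of $\al'$ with a nonseparating curve outside a neighborhood of $a_1\cup a_2$, along an arc missing $a_1\cup a_2$. In both cases Lemma \ref{base} gives $h(c,a_j)=1$ and $h(c,\al')=h(c,\be)=0$. So $[a_2,a_1,c]$ holds and (A) applies.

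\medskip
\noindent\emph{Case 2: $\nu=2$ and the signs are opposite.}
There are four cycles, one for each corner at a chosen vertex $p$. Some region contains corners on both sides of $\al$, and some region contains corners on both sides of $\be$. If neither pair of corners is opposite, the two pairs share a corner. So in any case some region contains two opposite corners. Join them by an arc in that region and slide its ends away from $p$ along $\al$. This gives a shortcut $e$ as in (A).

Let $U$ be a regular neighborhood of $\al\cup\be\cup e$. It has three boundary circles. Two of them, $z_1$ and $z_2$, are parallel to the cycles of the other two corners. Extend a parallel copy of $e$ across $\al$ at both ends, to an arc $\kappa\subset U$ from $z_1$ to $z_2$. The arc $\kappa$ misses $\be$, crosses each $a_j$ once, and can be isotoped off $\al'$ with its ends fixed.

Suppose first that $z_1,z_2$ lie on the same component of $\Si-U$. This is so whenever none of the four cycles separates $\Si$. Close up $\kappa$ in that component to a curve $c$, marked so that $c\ne\al'$. It is not isotopic to $\be$, since its algebraic intersection with $\al$ is $\pm2$. So $h(c,a_j)=1$ and $h(c,\al')=h(c,\be)=0$, and (A) applies.

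Now suppose $z_1,z_2$ lie on different components $U_1,U_2$ of $\Si-U$. Neither is a disc, as there are no bigons. Thus each $U_k$ has positive genus or two boundary circles, and contains a curve $\zeta_k$ which does not separate $\Si$. At least one of them, say $U_2$, has a single boundary circle, so some curve $\zeta\subset U_2$ meets $\zeta_2$ once. Let $c$ be the band sum of $\zeta_1$ and $\zeta_2$ along an extension of $\kappa$. It has odd intersection with $\zeta$, so it is nonseparating and is isotopic to neither $\be$ nor $\al'$. Hence $h(c,\be)=h(c,\al')=0$.

The curve $c$ meets $a_j$ twice, with opposite signs. The four cycles of $c\cup a_j$ are homologous mod $2$ to $\zeta_1$, $\zeta_2$, $\zeta_1+a_j$ and $\zeta_2+a_j$. None of these classes vanishes, the last two because they have odd intersection with $a_{3-j}$. So $i(c,a_j)=2$, and the situation already treated gives $h(c,a_j)=2$. Again (A) applies.

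\medskip
\noindent\emph{Case 3: $\nu\ge3$ and the pair is not alternating.}
By symmetry we may assume that two points consecutive on $\be$ have the same sign. Take $e$ parallel to the edge between them, and apply (B) and (A) with $c=\be^-$.

\medskip
\noindent\emph{Case 4: $\nu\ge3$ and the pair is alternating.}
Choose a region having a cycle on the left of $\al$ and a cycle on the right. Each cycle has vertices of both signs. We can choose distinct vertices $p$ on the first and $q$ on the second with the same sign. Indeed, otherwise both cycles would have the same two vertices and no others, and then $\be$ would have only two edges.

Join the corners at $p$ and $q$ by an arc $e_0$ in the region. Sliding its ends a little along the $\al$-sides of these corners gives a shortcut $e$ which misses $\be$. Each component of $\al-\{p,q\}$ contains a vertex, since the signs alternate. By (A) it is enough to derive a contradiction from $[a_1,a_2,\be]$.

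Let $\be_1$ be the arc of $\be$ between $p$ and $q$ which leaves $p$ on the right of $\al$, and let $\be_2$ be the other arc. Put $c=\be_1\cup e_0$ and $d=\be_2\cup e_0$. The curve $c$ crosses $\al$ in the same direction at $p$ and $q$, and the signs alternate along $\be_1$. So its algebraic intersection with $\al$ is $\pm1$, and it is nonseparating. Give it any marking. The arcs into which $\al$ cuts $c$ are $e_0$ and edges of $\be$, so $c$ forms no bigon with $\al$. Thus (B) gives $[a_2,a_1,c]$, and Lemma \ref{cross} gives $h(c,\be)\neq0$.

The curves $c$ and $\be$ are not isotopic, since $\nu$ is even. If the two corners were on the same side of $\be$, then $c$ could be pushed off $\be$, contrary to Lemma \ref{base}. So they are on opposite sides, and $i(c,\be)=i(c,d)=1$.

The $\al$-sides of the two corners now belong to the same component of $\al-\{p,q\}$. Call this open arc $\al_0$. Let $a$ be the one of $a_1,a_2$ which is isotopic to $\al_0\cup e_0$, and let $b$ be the other. Contract $e_0$ to a point. The eight half-edges at this point occur in the cyclic order
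$$a,\ c,\ b,\ d,\ a,\ c,\ b,\ d,$$
where the first four come from $p$. For $u$ before $v$ in the list $a,c,b,d$, consider the resolution of $u$ and $v$ at this point which joins their half-edges coming from $p$. These resolutions all have the same handedness. Lemmas \ref{triangle} and \ref{cross} are unchanged if every product $u*v$ and every triple is read backwards, so we may assume it is the handedness of $u*v$. Then $\al=a*b$ and, as unmarked curves, $\be=c*d$ and $d=\be*c$. We have $[b,a,c]$ and $[a,b,\be]$, so Lemma \ref{cross} gives
\begin{equation}\label{bac}
[\be,a,c].
\end{equation}
Put $n_j=|\al_0\cap\be_j|$, so that $1\le n_1+n_2\le\nu-3$. We apply \eqref{count} to $\be$, and to $c$ with the shortcut placed alongside $e_0$. This gives the first two of the relations
$$i(a,\be)=n_1+n_2,\qquad i(a,c)=n_1+1,\qquad i(a,d)\le n_2+1,$$
and the third is a direct count.

Suppose $n_1>0$. Then $a$ is not isotopic to $d$, because $i(a,c)>1$. By induction,
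$$h(a^-,\be*c)\le n_2+1<h(a^-,\be)+h(a^-,c).$$
So $[\be,c,a^-]$ holds. By \eqref{bac} we also have $[c,\be,a]$. Lemma \ref{cross} now gives $h(a,a^-)\ne0$, which is false.

Suppose $n_1=0$. Then $a$ meets $c$ once, and $a*c=\al_0\cup\be_1$. Push this curve off $\be_1$, so that it crosses $\be$ in $n_2+1$ points. The arcs into which $\be$ cuts it are edges of $\al$, up to sliding an endpoint along $\be$. So there is no bigon, and by induction
$$h(\be,a*c)=n_2+1=h(\be,a)+h(\be,c).$$
By Lemma \ref{triangle} this contradicts \eqref{bac}. \qed

\section{Entropy of the action on $M_r$}

In this section we prove the entropy bound in Theorems \ref{entropy} and \ref{genus}. There is nothing to prove if $g=0$ and $m\le3$. So we assume that $g=0$ and $m\ge4$, or that $g\ge1$ and $m\ge2$.

\subsection{A closed surface}
Recall the decomposition $S=S_0\cup P_1\cup\dots\cup P_l$ of \S3. Form $\Si$ by gluing a connected surface $B$ of genus two to the circles $\D_1,\dots,\D_m$, and a one-holed torus to each of the other circles. Place the disc $D$ in $B$. For $1\le j\le l$, let $S_j$ be the union of $P_j$ with the torus attached to $\D_{m+j}$. It is a two-holed torus.

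Call a curve in $S_j$, $0\le j\le l$, \emph{admissible} if it does not separate $S_j$. When $j=0$ and $g=0$, we ask instead that it bound a pair of pants with $\D_1$ and $\D_2$.

Choose one admissible curve in each $S_j$. The complement of these curves in $\Si$ is connected. If we surger $\Si$ along all of them except the one in $S_j$, then the complement of $S_j$ is still connected. Both statements hold because every piece remains joined to $B$. (When $g=0$, the part of $S_0$ outside the pair of pants contains $\D_3$.) Since $S_j$ has at least two boundary circles, none of them bounds a disc in the surgered surface. So intersection numbers of curves in $S_j$ may be computed in that surface.

Fix admissible curves $\ga_j\subset S_j$, with $i(\ga_j,\D_{m+j})>0$ for $j\ge1$. In a mapping torus, $1$-surgery on a copy of $\ga_j$ in a fiber composes the monodromy with a lift $\tau_j$ of $T_{\ga_j}^{\pm1}$ supported near $\ga_j$. For $J\subset\{0,\dots,l\}$ put $\tau_J=\prod_{j\in J}\tau_j$.

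\begin{lem}\label{product}
Let $F$ be an automorphism of $P$ which preserves each $S_j$ and its set of admissible curves. Then
$$\sum_J\dim I(Y_{\tau_JF})\ \ge\ \prod_{j=0}^l i(\ga_j,F\ga_j).$$
\end{lem}

\begin{proof}
Let $Y$ be the result of $0$-surgery on all the $\ga_j$ in one fiber of $Y_F$. Applying (I4) to each curve in turn shows that the left side is at least $\dim I(Y)$. All the groups involved are defined, since each manifold contains a copy of $\Si$.

Let $R$ be $\Si$ surgered along all the $\ga_j$. Then $Y$ is built from $R\times[0,1]$ by attaching 1-handles with belt circles $\ga_j$, then 2-handles along the curves $F\ga_j$, and then gluing the two ends. Since $\ga_i$ misses $F\ga_j$ for $i\ne j$, we may attach the handles in pairs, one index $j$ at a time. The level surfaces between the pairs are connected, homologous to $R$, and of the same genus. By (I3),
$$I(Y|R)\cong\bigotimes_{j=0}^l H(\ga_j,F\ga_j).$$
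Here the $j$-th factor is formed, for some markings, in the surface obtained by surgering $\Si$ along $F\ga_i$ for $i<j$ and along $\ga_i$ for $i>j$. By Theorem \ref{hi} its dimension is at least $i(\ga_j,F\ga_j)$.
\end{proof}

\subsection{Localization at the side-lengths}
We work on the moduli space $\N$ of $\Si$, with a fixed Riemannian metric. Write $\ell_j$ and $\Psi_j^s$ for the length function and bending flow of $\D_j$. Put
$$Z_\eps=\{x\in\N:\ |\ell_j(x)-r_j|\le\eps\ \text{ for }1\le j\le n\}.$$
We take $\eps>0$ so small that every interval $[r_j-2\eps,r_j+2\eps]$ lies in $(0,\pi)$. Let $\HH$ be the group of Hamiltonian diffeomorphisms of $\N$ which preserve $\ell_1,\dots,\ell_n$. The group $\Mod(S)$ acts on $\N$, by extension by the identity. It preserves these functions and so normalizes $\HH$.

\begin{prop}\label{local}
Let $a\subset S_0$ be admissible. There is a constant $C=C(a,\eps)$ such that for every curve $c\subset S_0$ and every $G\in\HH\,T_c$,
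$$i(a,c)^2\le C\,V(G,Z_\eps).$$
\end{prop}

\begin{proof}
Take $\ga_0=a$. We impose the first $m$ side-lengths by a symmetry, and the others by twisting. Constants below do not depend on $c$, $G$ or $p$.

The only relation among $\D_1,\dots,\D_m$ in $H_1(\Si;\Z/2)$ is that their sum vanishes. So there is $\eta\in H^1(\Si;\Z/2)$ with $\eta(\D_j)=1$ for $2\le j\le m$, and then $\eta(\D_1)=m-1$. If $m$ is even, let $\sigma$ be the identity. If $m$ is odd, let $\sigma$ be a diffeomorphism of $\Si$ which exchanges $\D_1$ and $\D_2$ by half twists in $S_0$ and in $B$, supported away from $a$, $D$ and the other circles $\D_j$. Put $\theta_J=\tau_J\eta\sigma$.

The map $\theta_J$ transforms the vector $(\ell_j-\pi/2)_{j\le m}$ linearly. It acts by $-1$, except that for odd $m$ it acts on the first two coordinates by a quarter turn. In either case $1$ is not an eigenvalue. Hence there is $\delta>0$ such that, for any map $G'$ preserving $\ell_1,\dots,\ell_m$,
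\begin{equation}\label{near}
d(x,\theta_JG'x)\le\delta\quad\Longrightarrow\quad x\in A:=\{|\ell_j-\pi/2|\le\eps\ \text{ for } j\le m\}.
\end{equation}

For $j>m$ choose a smooth function $\chi_j$ equal to $0$ on $[0,r_j-\eps]$ and to $1$ on $[r_j+\eps,\pi]$. Define
$$Q_j(x)=\Psi_j^{2\pi\chi_j(\ell_j(x))}(x),$$
which is the identity where $|\ell_j-r_j|\ge\eps$. The map $Q_jT_{\D_j}^{-2}$ is the time one map of a function of $\ell_j$ with derivative $2\pi\chi_j(\ell)-2\ell$. Up to constants this function is $-\ell^2$ near $0$ and $-(\pi-\ell)^2$ near $\pi$, so it is smooth on $\N$. Thus $Q_j$ is Hamiltonian isotopic to $T_{\D_j}^2$. Put $Q=\prod_{j>m}Q_j$.

For an integer $p\ge1$, apply Lemma \ref{product} to
$$F=\eta\,\sigma\Big(\prod_{j>m}T_{\D_j}^{2p}\Big)T_c.$$
We have $i(\ga_0,F\ga_0)=i(a,c)^2$, and $i(\ga_j,F\ga_j)\ge p$ for $j\ge1$. The action of $\tau_JF$ on $\N$ is Hamiltonian isotopic to $\theta_JQ^pG$. So (I5), Lemma \ref{crofton} and \eqref{near} give
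\begin{equation}\label{lower}
p^l\,i(a,c)^2\le C_1\sum_JV(\theta_JQ^pG,A)\le C_2\,V(Q^pG,A).
\end{equation}

On the compact set $|\ell_j-r_j|\le\eps$, the derivative of $Q_j^p$ is the sum of a derivative $d\Psi_j^s$ and a map of rank at most one and norm $O(p)$. The first term is bounded because the flow is periodic. So ${\rm id}\times Q_j^p$ multiplies volumes of any dimension by at most $O(p)$ over this set, and it is the identity elsewhere. The maps $G$ and $Q_j$ preserve all of $\ell_1,\dots,\ell_n$. Over $A-Z_\eps$, therefore, at most $l-1$ of the factors $Q_j^p$ contribute at each point. Hence
$$V(Q^pG,A)\le C_3\big(p^l\,V(G,Z_\eps)+p^{l-1}\,V(G,\N)\big).$$
Substitute this in \eqref{lower}, divide by $p^l$, and let $p\to\infty$ with $G$ fixed.
\end{proof}

We also need a version of Proposition \ref{soft} on $\N$.

\begin{lem}\label{softN}
For all sufficiently small $\eps$, every element of $\Delta$ agrees on $Z_\eps$ with an element of $\HH$.
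\end{lem}

\begin{proof}
Since all the maps preserve $Z_\eps$, it suffices to treat a twist $T_c$ about a soft curve. For each pair $i\ne j$ with $j>m$, we have $r_i+r_j\ne\pi$ or $r_i\ne r_j$. Choose $\eps$ so that the same inequality holds for $\ell_i,\ell_j$ throughout $Z_{2\eps}$. There are finitely many pairs, so this choice does not depend on $c$.

If $c$ is parallel to $\D_j$, take $H=\frac12\ell_j^2$. If $c$ bounds a pair of pants with $\D_i$ and $\D_j$, then $\ell_c$ omits $\pi$ or omits $0$ on $Z_{2\eps}$. Take respectively
$$H=\tfrac12\ell_c^2\qquad\text{or}\qquad H=\tfrac12(\pi-\ell_c)^2+\pi(\ell_i+\ell_j).$$
In each case $H$ is smooth on $Z_{2\eps}$, its flow preserves $\ell_1,\dots,\ell_n$, and its time one map is $T_c$. In the last case we use that regluing by $-1$ along all three boundary circles of the pair of pants does not change the flat bundle. Now multiply $H$ by a function of $\ell_1,\dots,\ell_n$ which equals $1$ near $Z_\eps$ and is supported in $Z_{3\eps/2}$.
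\end{proof}

\subsection{Lifting from $M_r$}

\begin{lem}\label{lift}
Let $\phi\in\Mod(S)$, and let $f$ be symplectically isotopic to $\phi$ on $M_r$. There is $\wt f\in\HH\,\phi$ with $\htop(\wt f|Z_0)\le\htop(f)$.
\end{lem}

\begin{proof}
Write $f=\psi_1\phi$, where $\psi_t$ is the flow of a Hamiltonian $H_t$. The preimage of $M_r$ in $\Hom(\pi_1S,SU(2))$ is a compact submanifold, because $(\ell_1,\dots,\ell_n)$ is a submersion at irreducible representations. Pull $H_t$ back to it, extend smoothly, and average over conjugation. Restricting representations to $S$, we obtain a smooth Hamiltonian $\wt H_t$ on $\N$. Let $\wt\psi_t$ be its flow and put $\wt f=\wt\psi_1\phi$.

The differential of $\wt H_t$ factors through $H^1(\Si;{\rm ad}\,\rho)\to H^1(S;{\rm ad}\,\rho)$. By Poincar\'e duality, its Hamiltonian vector comes from the corresponding class in $H^1(S,\D S;{\rm ad}\,\rho)$. This vector restricts to zero on the complement of $S$. So the flow preserves the traces of all loops in the complement, and hence the conjugacy class of $\rho$ on each complementary component. In particular $\wt\psi_1\in\HH$. On $Z_0$ the restriction of the vector to $S$ is the Hamiltonian vector of $H_t$. Finally $\wt H_t$ is invariant under the flows $\Psi_j^s$, so $\wt\psi_t$ commutes with them, as does $\phi$.

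Map $Z_0$ to $M_r\times X$ by restriction, where $X$ is the product of the character varieties of the components of $\Si-(S\cup D)$. Then $\wt f$ covers $f\times{\rm id}$. Two points of a fiber differ only in the gluings along the $\D_j$, and the centralizer of $\rho(\D_j)$ is a circle. So the fibers are orbits of the torus generated by $\Psi_1,\dots,\Psi_n$. Since $\wt f$ commutes with this compact group, its iterates are equicontinuous on each fiber, and the fibers have zero entropy. Now apply (E3).
\end{proof}

\subsection{Proof of the entropy bound}
Let $\phi\in\Mod(S)$ and let $f$ be symplectically isotopic to $\phi$. We may assume $\la=\la(\bar\phi)>1$. We first find an admissible curve $a\subset S_0$, and a curve $c\subset S$ bounding a pair of pants with $\D_1$ and $\D_2$, such that in $\bar S$
\begin{equation}\label{growth}
\limsup_{k\to\infty}\ i(a,\bar\phi^kc)^{1/k}\ge\la.
\end{equation}
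Choose finite families of curves of these two kinds, each of which fills $\bar S$. Let $u$ be an essential curve in a pseudo-Anosov piece with stretch factor $\la$, so that $\limsup i(u,\bar\phi^ku)^{1/k}=\la$. By compactness of the space of projective measured laminations, $i(u,\cdot)$ is at most a constant times the total intersection number with either family. Thus $i(u,\bar\phi^ku)\le C\sum_{a,c}i(a,\bar\phi^kc)$, and some pair satisfies \eqref{growth}.

Take $\wt f$ from Lemma \ref{lift}, and put
$$G_k=\wt f^{\,k}\,T_c\,\wt f^{-k}\in\HH\,T_{\phi^kc},\qquad c_k=(\phi^kc)^0\subset S_0.$$
Let $\eps$ be small. By Lemmas \ref{push} and \ref{softN}, the map $G_k$ agrees on $Z_\eps$ with an element of $\HH\,T_{c_k}$. Proposition \ref{local} therefore gives
$$i(a,\bar\phi^kc)^2=i(a,c_k)^2\le C\,V(G_k,Z_\eps),$$
with $C$ independent of $k$. The graph of $G_k|Z_\eps$ is the image of the graph of $T_c|Z_\eps$ under $(\wt f\times\wt f)^k$. By \eqref{growth} and (E1),
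$$2\log\la\le\htop(\wt f\times\wt f\,|\,Z_\eps\times Z_\eps)=2\,\htop(\wt f|Z_\eps).$$
Let $\eps\to0$. By (E2) and Lemma \ref{lift},
$$\log\la\le\htop(\wt f|Z_0)\le\htop(f).$$
This proves Theorem \ref{entropy} and the first statement of Theorem \ref{genus}. \qed

\section{The action up to isotopy}

\begin{prop}\label{kernel}
Let $g=0$, or let $g\ge1$ and $m\ge2$. If $\phi$ is trivial in $\pi_0\Symp(M_r)$, then $\bar\phi=1$.
\end{prop}

\begin{proof}
We may assume $m\ge4$ when $g=0$. The classes $\bar\phi$ which arise in this way form a normal subgroup $K$ of the pure mapping class group of $\bar S$. The entropy bound, applied with $f={\rm id}$, shows that $\la=1$ on $K$.

Suppose $\bar\phi\in K$ is nontrivial. For our values of $g$ and $m$, a pure mapping class which fixes every curve is trivial \cite[\S3.4]{FM}. So there is a curve $a$ with $a'=\bar\phi a\ne a$, and $T_a\equiv T_{a'}$ modulo $K$. Choose a curve $b$ with $i(b,a)=0<i(b,a')$, and put $b'=T_{a'}b$. Modulo $K$ we have
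$$T_{b'}=T_{a'}T_bT_{a'}^{-1}\equiv T_aT_bT_a^{-1}=T_b.$$
But $i(b,b')>0$, so by Thurston's construction \cite[\S14.1]{FM} the element $T_bT_{b'}^{-1}\in K$ is pseudo-Anosov on the subsurface filled by $b$ and $b'$. This is a contradiction.
\end{proof}

Theorem \ref{main} follows from Proposition \ref{kernel} and Corollary \ref{easy}. In positive genus, Proposition \ref{kernel} gives injectivity when $m=n$. When $m<n$, the twist about a curve surrounding $\D_1$ and $\D_n$ is a nontrivial element of the kernel, by Proposition \ref{soft}. This completes the proof of Theorem \ref{genus}.

\begin{proof}[Proof of Corollary \ref{smooth}]
For $r'$ in a small ball about $r$, the spaces $M_{r'}$ are the fibers of a proper submersion, and $\Ga_n$ acts fiberwise. After trivializing this bundle, the maps induced by $\phi$ on the different fibers are smoothly isotopic. Choose $r'$ with no coordinate equal to $\pi/2$. By Corollary \ref{easy}, $\phi$ is isotopic to the identity on $M_{r'}$, and hence on $M_r$. So the group $\Ga_m$ of Theorem \ref{main} maps trivially to $\pi_0\Diff(M_r)$. The last statement follows by applying Theorem \ref{entropy} to powers of a braid with $\bar\phi$ pseudo-Anosov.
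\end{proof}

\begin{rem}
Theorem \ref{main} determines the image of the pure braid group. We do not know whether this image is the whole kernel of $\pi_0\Symp(M_r)\to\pi_0\Diff(M_r)$ for $n\ge6$. In positive genus we have not determined the exact kernel of the action when $m<n$, and we have not treated $m\le1$.
\end{rem}

\end{document}
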